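\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\Be}{\mathcal{B}}
\newcommand{\wH}{\widehat{H}}
\newcommand{\tP}{\widetilde{\Phi}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[The semiclassical Davey--Stewartson II equation]{The infinite mass limit and the semiclassical Davey--Stewartson II equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the semiclassical limit of the density for the defocusing Davey--Stewartson II equation, for all times and for arbitrary smooth, compactly supported WKB initial data. The limit is given by two degenerate nonlinear Beltrami equations. The proof treats the scattering problem as a planar Dirac equation whose mass tends to infinity.
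\end{abstract}
\maketitle

\section{Introduction}
Consider the defocusing Davey--Stewartson II equation with a small dispersion parameter $\ve>0$,
\begin{equation}\label{ds}
 i\ve\partial_t q+\ve^2(\partial^2+\db^2)q=4\re\big(\partial\db^{-1}|q|^2\big)\,q,
 \qquad q(\cdot,0)=Ae^{iS/\ve}.
\end{equation}
Here $\partial=\partial/\partial z$ and $\db=\partial/\partial\bar z$, with $z\in\C$. The formal limit $\ve\to0$ is a hydrodynamic system. Computations indicate that its solutions break in finite time and that $q$ then develops rapid oscillations \cite{KR}. In one space dimension, the weak limit beyond the breaking time was found by Lax and Levermore for the Korteweg--de Vries equation \cite{LL}, and by Jin, Levermore and McLaughlin for the defocusing nonlinear Schr\"odinger equation \cite{JLM}.

The corresponding problem for \eqref{ds} was taken up by Assainova, Klein, McLaughlin and Miller \cite{AKMM}, whose work is the closest to ours. They derived a complex eikonal equation for the scattering problem, solved it for large values of the spectral parameter $k$, and conjectured that it governs the limit. They also showed that it can fail to have a global smooth solution for small $k$, and they treated radial data at $k=0$ rigorously. Estimates for large $k$ were proved in \cite{KSS}, and WKB approximations for non-elliptic Schr\"odinger equations were justified for analytic data and short times in \cite{CG}. To our knowledge, the limit of the scattering data and the limit of the solution at arbitrary times have both remained open.

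We find the limits of the corresponding densities. Our problem is related to the idea of Stockmeyer and Vugalter \cite{SV} that a large mass in a Dirac operator survives in the limit as a constraint on the spinor (see \cite{BCLS,BKMP} for later developments). They identify this constraint by combining uniform bounds and weak limits with one-dimensional exponential profiles. For $S=0$, the scattering problem of \eqref{ds} is the zero-energy equation of a Dirac operator with mass $2A/\ve$. Here the mass competes with the growth $e^{kz/\ve}$ imposed at infinity. As a result it constrains the phase of the spinor on a set that is not known in advance.

\subsection{Definitions and main result}
Throughout, $A\ge0$ and $S$ are smooth real functions with compact support in a disc $D_R=\{|z|<R\}$, and $0<\ve\le1$. Constants $C$ depend only on $A$, $S$ and $R$. We write
\[
 \Ca h(z)=\frac1\pi\int_\C\frac{h(\zeta)}{z-\zeta}\,d^2\zeta,\qquad \Be h=\partial\,\Ca h .
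\]
Thus $\db\,\Ca h=h$, and $\Be$ is unitary on $L^2(\C)$. The Jacobian of $\Xi=\xi+i\vartheta$ is
\[
 J(\Xi)=|\partial\Xi|^2-|\db\Xi|^2=\nabla\xi\wedge\nabla\vartheta .
\]
A subscript $z$ or $k$ indicates the variable in which an operation acts.

The scattering problem for a Schwartz function $q$ is the Dirac system
\begin{equation}\label{dirac}
 \ve\db\psi_1=q\psi_2,\qquad \ve\partial\psi_2=\bar q\psi_1,
\end{equation}
with the normalization
\begin{equation}\label{norm}
 e^{-kz/\ve}(\psi_1,\psi_2)\to(1,0)\quad\text{as } z\to\infty .
\end{equation}
The scattering transform of $q$ is
\begin{equation}\label{sdef}
 s(k)=\frac1{\pi\ve}\int_\C \bar q\,\psi_1\,e^{-\bar k\bar z/\ve}\,d^2z,\qquad k\in\C .
\end{equation}
We denote by $q^\ve$ the solution of \eqref{ds} and by $s^\ve$ the scattering transform of $Ae^{iS/\ve}$. Proposition \ref{ist} collects the known facts about these objects.

The limit is constructed in three steps. First, for $a\ge0$ let
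\[
 H_a(w)=\begin{cases} a^2/w,& |w|>a,\\ \bar w,& |w|\le a.\end{cases}
\]
For $k\in\C$ consider the equation
\begin{equation}\label{eik}
 h=H_{A}\big(k+\Be h-i\partial S\big),\qquad h\in L^2(\C).
\end{equation}
It has a unique solution $h_k$ of least norm (Proposition \ref{exist}). We set
\[
 \Phi(z,k)=kz+\Ca h_k(z),\qquad c(k)=\frac1\pi\int_\C h_k\,d^2z .
\]
Second, for almost every $k$ there is exactly one $1$-Lipschitz map $\wH(k,\cdot):\C\to\C$ such that
\begin{equation}\label{dual}
 \db_k\Phi(z,k)=\wH\big(k,\partial_k\Phi(z,k)\big)\quad\text{for almost every } z
\end{equation}
(Proposition \ref{law}). Third, for $(z,t)\in\C\times\R$ consider the equation
\begin{equation}\label{evol}
 g(k)=\wH\big(k,\,z+2itk+\Be g(k)\big),\qquad g\in L^2(\C).
\end{equation}

\begin{theorem}[Convergence of the density]\label{main}
There is $k_0>0$ such that $\wH(k,\cdot)=0$ for almost every $|k|>k_0$. Equation \eqref{evol} has a solution for every $(z,t)$, and
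\[
 d(z,t):=\frac1\pi\int_\C g\,d^2k
\]
does not depend on the choice of this solution. The function $d$ is Lipschitz, and $\Ca_z|q^\ve|^2\to d$ locally uniformly on $\C\times\R$ as $\ve\to0$. The function $\rho:=\db_z d$ satisfies $0\le\rho\le k_0^2$, and
\[
 \lim_{\ve\to0}\int_\C\chi(z)\,|q^\ve(z,t)|^2\,d^2z=\int_\C\chi(z)\,\rho(z,t)\,d^2z
\]
for every $t\in\R$ and every bounded continuous function $\chi$.
\end{theorem}

For $q=Ae^{iS/\ve}$ we put $\Phi^\ve=\ve\log\psi_1$. The logarithm is specified in Lemma \ref{similar}.

\begin{theorem}[Convergence of the scattering data]\label{direct}
For every $k\in\C$ we have $\im\Phi^\ve(\cdot,k)\to\im\Phi(\cdot,k)$ uniformly on $\C$ as $\ve\to0$. The function $c$ is Lipschitz, and
\[
 \lim_{\ve\to0}\int_\C\chi\,|s^\ve|^2\,d^2k=\int_\C\chi\,\db c\,d^2k
\]
for every bounded continuous function $\chi$.
\end{theorem}

\begin{remark}
(i) We assume no smallness, symmetry or analyticity, and we do not modify the initial data.

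(ii) Where $|\partial_z\Phi-i\partial S|>A$, equation \eqref{eik} reads $\db_z\Phi\,(\partial_z\Phi-i\partial S)=A^2$. Up to normalization this is the eikonal equation of \cite{AKMM}. On the remaining set, \eqref{eik} says that $\nabla_z(\im\Phi-S/2)=0$. This is the constraint left by the infinite mass.

(iii) The theorems concern weak limits. We do not describe the oscillations of $q^\ve$, and we do not prove the pointwise convergence of $s^\ve$ observed numerically for some data in \cite{AKMM}.
\end{remark}

The proof runs as follows. The function $\Phi^\ve$ obeys uniform bounds in both $z$ and $k$. The main estimate, Lemma \ref{compare}, says that the difference of two limiting exponents for the same masses has nonnegative Jacobian. Comparison with exponential solutions for constant mass then yields \eqref{eik}. This step uses the monotonicity method of Minty \cite{Mi} and the weak continuity of Jacobians.

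In the variable $k$ one has a Dirac system with potential $s^\ve$, and time enters only through the behaviour at infinity. We do not know the oscillations of $s^\ve$, so explicit solutions are not available. We compare instead with the functions $\Phi(z,\cdot)$, which come from $t=0$. Lemma \ref{range} shows that there are enough of them to determine the limit at every time.

Several ingredients have precedents. Logarithms of exponentially growing solutions were studied in both variables by Astala and P\"aiv\"arinta \cite{AP}. Nonlinear Beltrami equations in the spectral parameter appear formally in the theory of dispersionless hierarchies \cite{KMR}. The recovery of a uniformly elliptic Beltrami equation from a family of its solutions is studied in \cite{ACFJ}. The connection between complex eikonal equations and degenerate convex problems is due to Magnanini and Talenti \cite{MT}.

\section{Properties of $\Phi$}
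Put $\omega_a(w)=(1-a^2/|w|^2)^{1/2}$ if $|w|>a$, and $\omega_a(w)=0$ otherwise. Define
\begin{gather*}
 v_a(w)=w-\overline{H_a(w)}=\omega_a(w)^2w,\qquad V_a(w)=\omega_a(w)^3w,\\
 E_a(w,w')=|w-w'|^2-|H_a(w)-H_a(w')|^2 .
\end{gather*}
The following elementary inequalities are proved in Appendix \ref{appA}.

\begin{lemma}\label{alg}
Let $a\ge0$ and $w_0,w_1,w_2\in\C$. Write $\omega_j$, $v_j$, $V_j$ for the values at $w_j$, and $E_{jl}=E_a(w_j,w_l)$. Then
\begin{gather}
 E_{01}\ge\max(\omega_0,\omega_1)^2\,|w_0-w_1|^2\ge\tfrac19|V_0-V_1|^2,\label{alg1}\\
 |(v_1-v_0)\wedge(v_2-v_0)|\le2\Big(\sum_{j<l}|V_j-V_l|\Big)\Big(\sum_{j<l}E_{jl}^{1/2}\Big).\label{alg2}
\end{gather}
In particular, $H_a$ is $1$-Lipschitz.
\end{lemma}

We use the abbreviations
\[
 \Theta=\im\Phi,\qquad W=\partial_z\Phi-i\partial S,\qquad v=v_A(W),\qquad V=V_A(W).
\]
Since $\db_z\Phi=H_A(W)$, we have
\begin{equation}\label{vtheta}
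 v=2i\,\partial_z(\Theta-S/2).
\end{equation}

\begin{proposition}\label{exist}
For every $k$, equation \eqref{eik} has a unique solution $h_k$ of least norm. If $\tilde h$ is any solution, then $\eta=\Ca(\tilde h-h_k)$ is real and vanishes outside $D_R$. Moreover, $\nabla\eta=0$ almost everywhere on $\{v(\cdot,k)\ne0\}$.
\end{proposition}

\begin{proof}
The right side of \eqref{eik} defines a $1$-Lipschitz map $T$ of $L^2(\C)$ into the bounded closed convex set $\{|h|\le A\}$. For $0<\kappa<1$ let $h_k^\kappa$ be the fixed point of $\kappa T$. By Browder's theorem \cite{Br}, $h_k^\kappa$ converges in norm, as $\kappa\to1$, to the unique fixed point of $T$ of least norm.

Let $\widetilde W=k+\Be\tilde h-i\partial S$. Since $\Be$ is unitary, $\int E_A(\widetilde W,W)\,d^2z=0$. By \eqref{alg1}, at almost every point either $\widetilde W=W$ or $|\widetilde W|,|W|\le A$. In both cases $v_A(\widetilde W)=v$, so $\nabla\im\eta=0$ by \eqref{vtheta}. Where $v\neq0$ or $A=0$ we have $\widetilde W=W$, and hence $\nabla\eta=0$. Since $\eta$ vanishes at infinity, the claims follow.
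\end{proof}

\begin{proposition}\label{kdep}
For all $z,z',k,k'\in\C$ and $r>0$ we have
\begin{gather}
 |\Phi(z,k')-\Phi(z,k)-(k'-k)z|\le3R\,|k'-k|,\label{lip}\\
 \int_{D_r}E_A\big(W(\cdot,k'),W(\cdot,k)\big)\,d^2z\le\pi(r+3R)^2|k'-k|^2,\label{energy}\\
 J_k\big(\Phi(z',\cdot)-\Phi(z,\cdot)\big)\ge0\quad\text{almost everywhere.}\label{kmon}
\end{gather}
\end{proposition}

\begin{proof}
Let $\Phi_\kappa=kz+\Ca h_k^\kappa$. For $k'\ne k$, the function
\[
 f=\frac{\Phi_\kappa(\cdot,k')-\Phi_\kappa(\cdot,k)}{k'-k}\in W^{1,2}_{\rm loc}(\C)
\]
satisfies $|\db f|\le\kappa|\partial f|$, is holomorphic outside $D_R$, and equals $z+O(1/z)$ at infinity. Such a function is a homeomorphism of $\C$, and $|f|\le2R$ on $D_R$ by Koebe's theorem; see \cite[Sections 2.10 and 5.3]{AIM}. Thus $|f-z|\le3R$ on $D_R$, and by the maximum principle on all of $\C$. It follows that
\[
 \int_{D_r}J(f)\,d^2z=|f(D_r)|\le\pi(r+3R)^2.
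\]
As $\kappa\to1$, $\Phi_\kappa(\cdot,k)$ converges to $\Phi(\cdot,k)$ uniformly and in $W^{1,2}_{\rm loc}$. This gives \eqref{lip} and \eqref{energy}.

Let $z'\ne z$. Since every $f$ above is injective, so is $k\mapsto\Phi_\kappa(z',k)-\Phi_\kappa(z,k)$. This map differs from $k\mapsto(z'-z)k$ by a bounded function. It is therefore an orientation-preserving homeomorphism, and its Jacobian is nonnegative. These maps are Lipschitz uniformly in $\kappa$, so \eqref{kmon} follows from the weak continuity of Jacobians.
\end{proof}

\subsection{The equation in the spectral variable}
By \eqref{alg1} and \eqref{energy}, the difference quotients of $V$ in $k$ are bounded in $L^2_{\rm loc}(\C^2)$. Hence $\nabla_kV\in L^2_{\rm loc}(\C^2)$, and the difference quotients converge strongly in this space. We set
\[
 G=\{(z,k):\nabla_kV(z,k)\ne0\},\qquad G_k=\{z:(z,k)\in G\}.
\]

\begin{lemma}\label{range}
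For almost every $k$ the following holds. For every nonempty open set $U\subset\R^2$, the set $\{z\in G_k:\nabla_k\Theta(z,k)\in U\}$ has positive measure.
\end{lemma}

\begin{proof}
It suffices to treat one $U$ from a countable base. Let $N$ be a bounded measurable set of values of $k$ for which the set in question is null. We show that $|N|=0$. Choose $0\le\varphi\in C_c(U)$ with $\int\varphi=1$. For $\tau>0$ let
\[
 P_\tau(z,k)=\tau^{-1}\big(\Theta(z,k+\tau)-\Theta(z,k),\ \Theta(z,k+i\tau)-\Theta(z,k)\big).
\]
The map $P_\tau(\cdot,k)$ is continuous and belongs to $W^{1,2}_{\rm loc}$. By \eqref{lip} it stays within distance $6R$ of $z\mapsto(\im z,\re z)$. Hence it has degree $-1$, and $\varphi(P_\tau)$ vanishes for $z$ outside a disc $D_r$ that does not depend on $k$ or $\tau$. The degree formula gives
\begin{equation}\label{degree}
 |N|=-\int_{D_r\times N}\varphi(P_\tau)\det\nabla_zP_\tau\,d^2z\,d^2k .
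\end{equation}
Let $w_0,w_1,w_2$ be the values of $W(z,\cdot)$ at $k$, $k+\tau$, $k+i\tau$. By \eqref{vtheta} and \eqref{alg2},
\[
 |\det\nabla_zP_\tau|\le2X_\tau Y_\tau,\qquad
 X_\tau=\frac1\tau\sum_{j<l}|V_j-V_l|,\quad Y_\tau=\frac1\tau\sum_{j<l}E_{jl}^{1/2}.
\]
By \eqref{energy}, $Y_\tau$ is bounded in $L^2(D_r\times N)$. As $\tau\to0$, $X_\tau$ converges in $L^2(D_r\times N)$ to a function $X$ that vanishes outside $G$, and $P_\tau\to\nabla_k\Theta$ almost everywhere. Therefore $\varphi(P_\tau)X_\tau\to\varphi(\nabla_k\Theta)X$ in $L^2(D_r\times N)$. This limit is zero by the choice of $N$. Thus the right side of \eqref{degree} tends to zero.
\end{proof}

\begin{proposition}\label{law}
For almost every $k$ there is a unique $1$-Lipschitz map $\wH(k,\cdot)$ satisfying \eqref{dual}. Moreover, if $w,y\in\C$ satisfy
\begin{equation}\label{test}
 |y-\db_k\Phi(z,k)|\le|w-\partial_k\Phi(z,k)|\quad\text{for almost every } z\in G_k,
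\end{equation}
then $y=\wH(k,w)$.
\end{proposition}

\begin{proof}
By \eqref{kmon} and Fubini's theorem, for almost every $k$ the essential range of $z\mapsto(\partial_k\Phi,\db_k\Phi)$ is the graph of a $1$-Lipschitz map on a subset of $\C$. Kirszbraun's theorem extends this map to a $1$-Lipschitz map $\wH(k,\cdot)$ on $\C$. Uniqueness follows from the second assertion, which we now prove.

To a pair $(w,y)$ associate $(p,j)=(w-\bar y,w+\bar y)$. For any two pairs,
\[
 (p-p')\cdot(j-j')=|w-w'|^2-|y-y'|^2,
\]
where the dot is the scalar product of $\R^2$. Let $(p_1,j_1)$ correspond to the pair in \eqref{test}, and $(p_2,j_2)$ to $(w,\wH(k,w))$. Let $(p(z),j(z))$ correspond to $(\partial_k\Phi,\db_k\Phi)$. Then
\[
 (p_l-p(z))\cdot(j_l-j(z))\ge0,\qquad l=1,2,
\]
for almost every $z\in G_k$. Here $p(z)=2i\partial_k\Theta$, and $j(z)-p(z)$ is bounded by \eqref{lip}. By Lemma \ref{range} we may choose a sequence of such $z$ along which $p(z)\to(p_1+p_2)/2$ and $j(z)$ converges. Adding the two limiting inequalities gives
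\[
 0\le(p_1-p_2)\cdot(j_1-j_2)=-|y-\wH(k,w)|^2.\qedhere
\]
\end{proof}

Equation \eqref{eik} need not determine $\re\Phi$. The next lemma shows that there is no ambiguity on $G$.

\begin{lemma}\label{realpart}
Let $\tP\in W^{1,2}_{\rm loc}(\C^2)$. Assume that, for almost every $k$, we have $\tP(\cdot,k)=kz+\Ca\tilde h_k$, where $\tilde h_k$ solves \eqref{eik}. Then $\nabla_k\tP=\nabla_k\Phi$ almost everywhere on $G$.
\end{lemma}

\begin{proof}
Let $\eta=\tP-\Phi$ and $\eta_k=\eta(\cdot,k)$. Then $|\eta|\le C$, and Proposition \ref{exist} applies to $\eta_k$. Take $k'=k+\tau$ or $k'=k+i\tau$, and write $\Phi(\cdot,k')-\Phi(\cdot,k)=\xi+i\vartheta$. Since $H_A$ is $1$-Lipschitz, the Jacobians
\[
 E=\nabla\xi\wedge\nabla\vartheta,\qquad
 \widetilde E=\nabla(\xi+\eta_{k'}-\eta_k)\wedge\nabla\vartheta
\]
are nonnegative. They have the same integral over $D_R$, because $\eta_{k'}-\eta_k$ vanishes outside $D_R$. By \eqref{energy} this integral is at most $C\tau^2$.

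We claim that $|\nabla\eta_k\wedge\nabla\vartheta|\le E+\widetilde E$ almost everywhere. If $v(z,k)\ne0$, then $\nabla\eta_k=0$. If $v(z,k)=v(z,k')=0$, then $\nabla\vartheta=0$ by \eqref{vtheta}. In the remaining case $\nabla\eta_{k'}=0$, so $\nabla\eta_k\wedge\nabla\vartheta=E-\widetilde E$. This proves the claim.

By \eqref{lip}, $|\xi|\le4R\tau$ on $D_R$. Integration by parts now gives
\[
 \int\eta_k^2E\,d^2z=-2\int\xi\,\eta_k\,\nabla\eta_k\wedge\nabla\vartheta\,d^2z\le C\tau^3.
\]
We use \eqref{alg1}, divide by $\tau^2$, integrate over a bounded set of $k$, and let $\tau\to0$. The result is $\eta\nabla_kV=0$. Thus $\eta=0$ almost everywhere on $G$. The gradient of a Sobolev function vanishes almost everywhere on its zero set, and the lemma follows.
\end{proof}

\section{Properties of $\Phi^\ve$}
We use the inverse scattering theory of Beals and Coifman \cite{BC} and Sung \cite{Su}; see also \cite{Pe,NRT}. Those works have $\ve=1$. The form below is obtained by the substitution $(q,k,t)\mapsto(q/\ve,k/\ve,\ve t)$ and a change of normalization.

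\begin{proposition}\label{ist}
Let $q$ be a Schwartz function. For every $k$, problem \eqref{dirac}--\eqref{norm} has a unique solution, and this solution is $C^1$ in $(z,k)$. The function $s$ is a Schwartz function, $\|s\|_2=\|q\|_2$, and the scattering transform of $s$ is $q$. Moreover,
\begin{equation}\label{kdirac}
 \ve\db_k\psi_1=s\bar\psi_2,\qquad\ve\partial_k\bar\psi_2=\bar s\psi_1,
\end{equation}
and $e^{-kz/\ve}(\psi_1,\bar\psi_2)\to(1,0)$ as $k\to\infty$.

The solution $q^\ve(\cdot,t)$ of \eqref{ds} exists for all $t$ and is a Schwartz function. Its scattering transform is $s^\ve(k)e^{-it(k^2+\bar k^2)/\ve}$.
\end{proposition}

Thus the theory is symmetric under $(z,q,\psi_2)\leftrightarrow(k,s,\bar\psi_2)$. We also note that, for any solution of \eqref{dirac} and any $|\lambda|=1$,
\begin{equation}\label{real}
 F_\lambda=\lambda\psi_1+\bar\lambda\bar\psi_2\quad\text{satisfies}\quad\ve\db F_\lambda=q\bar F_\lambda .
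\end{equation}

\begin{lemma}\label{similar}
In the setting of Proposition \ref{ist} we have $|\psi_2|<|\psi_1|$ and $\psi_1=e^{\Phi^\ve/\ve}$, where
\begin{equation}\label{rep}
 \Phi^\ve=kz+\Ca_z(q\psi_2/\psi_1)=kz+\Ca_k(s\bar\psi_2/\psi_1).
\end{equation}
Furthermore, $z\bar\psi_2/\psi_1\to\bar s(k)$ as $z\to\infty$, and
\begin{equation}\label{trace}
 \frac1\pi\int\db_z\Phi^\ve\,d^2z=\Ca|s|^2(k),\qquad
 \frac1\pi\int\db_k\Phi^\ve\,d^2k=\Ca|q|^2(z).
\end{equation}
\end{lemma}

\begin{proof}
We argue as in the classical similarity principle. Let $u=\Ca(q\bar F_\lambda/F_\lambda)$, where the quotient is set to zero at zeros of $F_\lambda$. By \eqref{real}, $F_\lambda e^{-(kz+u)/\ve}$ is entire. It tends to $\lambda$ at infinity, so it is constant. Hence no $F_\lambda$ has a zero, which means that $|\psi_1|\ne|\psi_2|$ everywhere. By \eqref{norm}, $|\psi_2|<|\psi_1|$.

Liouville's theorem shows in the same way that both expressions in \eqref{rep} are continuous branches of $\ve\log\psi_1$ on $\C^2$. Their difference tends to zero when $|z|$ and $|k|$ both tend to infinity, so they coincide.

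For fixed $q$ and $\ve$, \eqref{rep} shows that $|\psi_1e^{-kz/\ve}|$ is bounded above and away from zero. Also,
\[
 \bar\psi_2e^{-kz/\ve}=\ve^{-1}\Ca_z\big(q\bar\psi_1e^{-kz/\ve}\big).
\]
Hence $z\bar\psi_2/\psi_1\to\bar s$ as $z\to\infty$, boundedly in $k$. Let $c^\ve(k)$ be the left side of the first identity in \eqref{trace}. As $z\to\infty$, we have
\[
 z(\Phi^\ve-kz)\to c^\ve,\qquad z\,\db_k\Phi^\ve\to|s|^2,
\]
again boundedly in $k$. Thus $\db c^\ve=|s|^2$ in the sense of distributions. By dominated convergence $c^\ve(k)\to0$ as $k\to\infty$, so $c^\ve=\Ca|s|^2$. The second identity follows by symmetry.
\end{proof}

\subsection{Jacobian estimates}
For $0<\delta\le1$, let $b$ be the function equal to $\pi/(2\delta)$ on $[-\delta,\delta]+\pi\mathbb Z$ and to zero elsewhere. Its primitive $\beta(x)=\int_0^xb$ is odd and satisfies
\begin{equation}\label{beta}
 |\beta(x)-x|\le\pi/2,\qquad \beta(x)\ge x/2\quad(x\ge0).
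\end{equation}

\begin{lemma}\label{stair}
Let $\Xi=\xi+i\vartheta\in W^{1,2}_{\rm loc}$ satisfy $|\db\Xi|\le2Q|\sin(\vartheta/\ve)|+r$, where $Q$ and $r$ are nonnegative functions. Then
\[
 \nabla\xi\wedge\nabla\big(\ve\beta(\vartheta/\ve)\big)=b(\vartheta/\ve)J(\Xi)\ge-4\pi\delta Q^2-\frac\pi\delta r^2 .
\]
\end{lemma}

\begin{proof}
The equality is the chain rule. Where $b(\vartheta/\ve)\ne0$ we have $|\sin(\vartheta/\ve)|\le\delta$. At such points $J(\Xi)\ge-|\db\Xi|^2\ge-8\delta^2Q^2-2r^2$.
\end{proof}

Fix a sequence $\ve_n\to0$ and a sequence $(q_n)$ that is bounded in $L^2_{\rm loc}(\C)$. We call $\Psi$ a \emph{limit phase} for $(q_n)$ if, on every disc $D$, it is the weak $W^{1,2}(D)$ limit of functions $\Psi_n$ satisfying
\begin{equation}\label{phase}
 \db\Psi_n=q_n\exp(-2i\im\Psi_n/\ve_n).
\end{equation}
The functions $\Psi_n$ may depend on $D$. The property is inherited by subsequences.

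\begin{lemma}\label{compare}
(i) Let $(\psi_{1,n},\psi_{2,n})$ be $C^1$ solutions of \eqref{dirac} on $\C$, with $\ve=\ve_n$ and $q=q_n$, such that $|\psi_{2,n}|<|\psi_{1,n}|$. If continuous branches of $\ve_n\log\psi_{1,n}$ converge to $\Psi$ in $L^2_{\rm loc}$, then $\Psi$ is a limit phase for $(q_n)$.

(ii) Let $\Psi$ and $\Psi'$ be limit phases for $(q_n)$ and $(q_n')$. For $0\le\chi\in C_c^\infty(\C)$ and $0<\delta\le1$,
\[
 \int\chi\,J(\Psi-\Psi')\ge-\limsup_{n\to\infty}\int\chi\Big(4\pi\delta|q_n|^2+\frac\pi\delta|q_n-q_n'|^2\Big).
\]
In particular, if $q_n=q_n'$, then $J(\Psi-\Psi')\ge0$ almost everywhere.
\end{lemma}

\begin{proof}
(i) By \eqref{real}, the function
\[
 \Psi_n=\ve_n\log\psi_{1,n}+\ve_n\log\lambda+\ve_n\log\big(1+\bar\lambda^2\bar\psi_{2,n}/\psi_{1,n}\big)
\]
solves \eqref{phase} for every $|\lambda|=1$. The last two logarithms are principal values. For $|f|<1$, the mean of $|\log(1+\bar\lambda^2f)|^2$ over $\lambda$ is $\sum_{m\ge1}|f|^{2m}/m^2\le\pi^2/6$. We can therefore choose $\lambda=\lambda_n$ so that $\Psi_n\to\Psi$ in $L^2$ on a disc containing $\overline D$. Since $|\db\Psi_n|=|q_n|$, the interior estimate for $\db$ bounds $\Psi_n$ in $W^{1,2}(D)$.

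(ii) Work on a disc containing the support of $\chi$. By \eqref{phase}, Lemma \ref{stair} applies to $\Psi_n-\Psi_n'=\xi_n+i\vartheta_n$ with $Q=|q_n|$ and $r=|q_n-q_n'|$. Write $\Psi-\Psi'=\xi+i\vartheta$ and $\beta_n=\ve_n\beta(\vartheta_n/\ve_n)$. By \eqref{beta} and Rellich's theorem, $\beta_n\to\vartheta$ in $L^2$. Hence
\[
 \int\chi\,\nabla\xi_n\wedge\nabla\beta_n=-\int\beta_n\,\nabla\xi_n\wedge\nabla\chi
 \longrightarrow-\int\vartheta\,\nabla\xi\wedge\nabla\chi=\int\chi\,J(\Psi-\Psi').
\]
This proves the inequality. For the last assertion let $\delta\to0$.
\end{proof}

Lemma \ref{stair} also controls the scattering data for large $k$. The following bound is proved in Appendix \ref{appB}.

\begin{lemma}\label{tail}
There are $k_0,C>0$ such that $|s^\ve(k)|\le C\ve^2|k|^{-3}$ for all $|k|\ge k_0$ and $0<\ve\le1$.
\end{lemma}

\section{Proof of the main theorems}
In this section $\Phi^\ve$ refers to the initial datum $q=Ae^{iS/\ve}$.

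\begin{lemma}\label{limit}
Let $k\in\C$ and $\ve_n\to0$. If $\db_z\Phi^{\ve_n}(\cdot,k)\rightharpoonup h$ in $L^2(\C)$, then $h$ solves \eqref{eik}, and $\Phi^{\ve_n}(\cdot,k)\to kz+\Ca h$ uniformly.
\end{lemma}

\begin{proof}
The uniform convergence follows from \eqref{rep} and $|\db_z\Phi^\ve|\le A$. By Lemma \ref{compare}(i), $\Psi=kz+\Ca h$ is a limit phase for $q_n=Ae^{iS/\ve_n}$.

We construct comparison functions. Let $a\ge0$, $|w|>a$ and $\sigma\in\C$. Put $L(z)=wz+a^2\bar z/w$, and let $\ell$ be the real-valued linear function with $\db\ell=-i\sigma/2$. The spinor $(1,a/w)e^{L/\ve}$ solves \eqref{dirac} with the constant potential $a$. Hence $L$ is a limit phase for this constant. Let $L_n$ be the corresponding functions in \eqref{phase}. Then $\Psi_n'=L_n+iS/2+\ell$ satisfies
\[
 \db\Psi_n'=ae^{iS/\ve_n}e^{-2i\im\Psi_n'/\ve_n}+\tfrac i2(\db S-\sigma).
\]
On the disc under consideration this is \eqref{phase} with a potential $q_n'$ such that $|q_n-q_n'|\le|A-a|+|\db S-\sigma|$. The proof of Lemma \ref{compare}(ii) takes place on a single disc, so it gives
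\[
 J\big(\Psi-L-\tfrac i2S-\ell\big)\ge-4\pi\delta A^2-\frac\pi\delta\big(|A-a|+|\db S-\sigma|\big)^2
\]
almost everywhere.

Fix a point $z$ at which this holds for a countable dense set of parameters $(a,w,\sigma,\delta)$. Let $a\to A(z)$ and $\sigma\to\db S(z)$, and then $\delta\to0$. With $w_*=\partial\Psi(z)-i\partial S(z)$ we obtain
\[
 |h(z)-H_{A(z)}(w)|\le|w_*-w|\qquad\text{for all }|w|\ge A(z).
\]
If $|w_*|\ge A(z)$, we take $w=w_*$. Otherwise, consider
\[
 w\mapsto|h(z)-\bar w|^2-|w_*-w|^2 .
\]
This function is affine and nonpositive on the circle $|w|=A(z)$, so it is nonpositive at $w_*$. In both cases $h(z)=H_{A(z)}(w_*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{direct}]
By Proposition \ref{exist}, $\im\Ca h$ and $\int h$ are the same for all solutions of \eqref{eik}. Weak compactness and Lemma \ref{limit} therefore give the convergence of $\im\Phi^\ve$. Together with \eqref{trace}, they also show that $\Ca|s^\ve|^2\to c$ pointwise and boundedly. Hence $|s^\ve|^2\to\db c$ in the sense of distributions. The measures $|s^\ve|^2d^2k$ have fixed mass and are tight by Lemma \ref{tail}, so the convergence extends to bounded continuous test functions. Finally, $c$ is Lipschitz by \eqref{lip} and Cauchy's estimate on $|z|=R$.
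\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k_0$ be as in Lemma \ref{tail}, and put $D=\{|k|<k_0\}$. Take any sequence $(\ve_n,z_n,t_n)\to(0,z_*,t_*)$. We pass to subsequences without changing the notation.

\smallskip\noindent\emph{Step 1: Comparison functions.}
By \eqref{rep}, $\Phi^\ve-kz$ is uniformly bounded. Its $z$-gradient is bounded in $L^2(d^2z)$ uniformly in $k$, and its $k$-gradient is bounded in $L^2(d^2k)$ uniformly in $z$. We may therefore assume that $\Phi^{\ve_n}\to\tP$ in $L^2_{\rm loc}(\C^2)$, with $\tP\in W^{1,2}_{\rm loc}(\C^2)$. We may also assume that almost every slice in either variable converges in $L^2_{\rm loc}(\C)$. Lemmas \ref{limit} and \ref{realpart} give
\begin{equation}\label{same}
 \nabla_k\tP=\nabla_k\Phi\quad\text{almost everywhere on }G.
\end{equation}
By \eqref{kdirac} and Lemma \ref{compare}(i), $\tP(z,\cdot)$ is a limit phase for $(s^{\ve_n})$ for almost every $z$.

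Lemma \ref{tail} shows that $\db_k\tP=0$ for $|k|>k_0$. By \eqref{same}, for almost every such $k$ condition \eqref{test} holds with $y=0$ and any $w$. Thus $\wH(k,\cdot)=0$ for almost every $k\notin D$.

\smallskip\noindent\emph{Step 2: The limit at time $t_*$.}
Let $(\psi_{1,n},\psi_{2,n})$ solve \eqref{dirac}--\eqref{norm} for $q^{\ve_n}(\cdot,t_n)$. We evaluate it at $z_n$ and regard it as a function of $k$. By Proposition \ref{ist}, the pair
\[
 \big(e^{it_nk^2/\ve_n}\psi_{1,n},\ e^{-it_n\bar k^2/\ve_n}\bar\psi_{2,n}\big)
\]
solves the Dirac system in $k$ with the \emph{initial} scattering data $s^{\ve_n}$ as potential. By Lemma \ref{similar}, its first component is $\exp\big((kz_n+it_nk^2+\Ca g_n)/\ve_n\big)$, where
\[
 |g_n|\le|s^{\ve_n}|,\qquad\frac1\pi\int g_n\,d^2k=\big(\Ca|q^{\ve_n}(\cdot,t_n)|^2\big)(z_n).
\]
We may assume that $g_n\rightharpoonup g$ in $L^2$. Outside $D$, Lemma \ref{tail} shows that $g_n\to0$ in $L^1\cap L^\infty$. Hence $\int g_n\to\int g$, and $\Ca g_n\to\Ca g$ in $L^2_{\rm loc}$. By Lemma \ref{compare}(i),
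\[
 \Psi=kz_*+it_*k^2+\Ca g
\]
is a limit phase for $(s^{\ve_n})$.

Lemma \ref{compare}(ii) now gives $J_k(\Psi-\tP(z,\cdot))\ge0$ for almost every $(z,k)$. By \eqref{same} and Fubini's theorem, for almost every $k$ condition \eqref{test} holds with $w=\partial\Psi(k)$ and $y=g(k)$. Proposition \ref{law} shows that $g$ solves \eqref{evol} at $(z_*,t_*)$. In particular, a solution exists.

\smallskip\noindent\emph{Step 3: Uniqueness of the limit.}
Let $g$ and $g'$ solve \eqref{evol} at $(z,t)$ and $(z',t')$. Put
\[
 u=g-g',\qquad p(k)=z-z'+2i(t-t')k,\qquad m=\frac1\pi\int u\,d^2k.
\]
The function $u$ vanishes outside $D$. On $D$ we have $\Ca(\bar k^j1_D)=\bar k^{j+1}/(j+1)$, and therefore
\[
 \int_D\bar p\,\Be u=\int u\,\Be(\bar p1_D)=0 .
\]
Since $\wH(k,\cdot)$ is $1$-Lipschitz and $\Be$ is unitary,
\[
 \|u\|_2^2\le\int_D|p+\Be u|^2=\int_D|p|^2+\|u\|_2^2-\int_{\C\setminus D}|\Be u|^2 .
\]
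Outside $D$, the function $\Be u$ is holomorphic with leading term $-m/k^2$. Hence the last integral is at least $\pi|m|^2/k_0^2$, and
\[
 |m|^2\le k_0^4\big(|z-z'|^2+2k_0^2|t-t'|^2\big).
\]
Thus $d$ is well defined and Lipschitz, and $|\db_zd|\le k_0^2$. Since the sequence in Step 2 was arbitrary, $\Ca_z|q^\ve|^2\to d$ locally uniformly. For each $t$ it follows that $|q^\ve(\cdot,t)|^2\to\rho(\cdot,t)$ in the sense of distributions. In particular, $\rho\ge0$.

\smallskip\noindent\emph{Step 4: No mass escapes.}
For $|z|>R$ write $\Phi-kz=\sum_{j\ge1}c_j(k)z^{-j}$, so that $c_1=c$. By \eqref{lip}, $c_j$ has Lipschitz constant at most $3R^{j+1}$. For almost every $k$ we may thus differentiate term by term. We obtain holomorphic functions of $z$,
\[
 \partial_k\Phi=z+O(|z|^{-1}),\qquad\db_k\Phi=\db c(k)/z+O(|z|^{-2}),
\]
with errors uniform in $k$. By Rouch\'e's theorem the first takes every sufficiently large value. Then \eqref{dual} gives $\wH(k,w)=\db c(k)/w+O(|w|^{-2})$. Together with the Lipschitz bound this implies $(1+|w|)|\wH(k,w)|\le C$.

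Fix $t$, let $g$ solve \eqref{evol}, and put $y=2itk+\Be g$. Then $y$ is bounded in $L^2(D)$ uniformly in $z$, so $|z+y|\to\infty$ in measure on $D$ as $z\to\infty$. We have
\[
 zg=(z+y)\wH(k,z+y)-y\wH(k,z+y).
\]
In $L^1(D)$, the first term tends to $\db c$ by bounded convergence. The second tends to zero by the Cauchy--Schwarz inequality. Green's formula, Theorem \ref{direct} and Lemma \ref{tail} now give
\[
 \int\rho(z,t)\,d^2z=\pi\lim_{z\to\infty}z\,d(z,t)=\int_D\db c\,d^2k=\int A^2\,d^2z .
\]
This is also the mass of $|q^\ve(\cdot,t)|^2$. Hence the convergence in Step 3 extends to all bounded continuous test functions.
\end{proof}

\appendix
\section{Proof of Lemma \ref{alg}}\label{appA}
Each of the two assertions is invariant under permutations of the points it involves. We may therefore assume that $|w_0|$ is largest. If $|w_0|\le a$, all terms vanish. Let $|w_0|>a$.

If $|w_1|>a$, then $|H_a(w_0)-H_a(w_1)|=a^2|w_0-w_1|/|w_0w_1|$. If $|w_1|\le a$, this difference has modulus $|a^2-w_0\bar w_1|/|w_0|$, and
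\[
 |a^2-w_0\bar w_1|^2-a^2|w_0-w_1|^2=(a^2-|w_0|^2)(a^2-|w_1|^2)\le0 .
\]
In both cases $|H_a(w_0)-H_a(w_1)|\le a|w_0-w_1|/|w_0|$. This is the first inequality in \eqref{alg1}.

For $|w|>a$, the differential of $V_a$ has singular values $\omega^3$ and $\omega^3+3\omega(1-\omega^2)$. Both are at most $3\omega$. Thus $V_a$ is $3\omega_0$-Lipschitz on $\{|w|\le|w_0|\}$, which gives the second inequality.

To prove \eqref{alg2}, note that $V_j=\omega_jv_j$ and
\[
 (V_0-V_j)\cdot(v_0-v_j)=\frac{\omega_0+\omega_j}2|v_0-v_j|^2+\frac{\omega_0-\omega_j}2\big(|v_0|^2-|v_j|^2\big).
\]
The last term is nonnegative, so $\omega_0|v_j-v_0|\le2|V_j-V_0|$. Let $\perp$ denote the component orthogonal to $w_0$. By \eqref{alg1},
\[
 |(v_j-v_0)^\perp|=\omega_j^2\,|(w_j-w_0)^\perp|\le\omega_0E_{0j}^{1/2}.
\]
Now \eqref{alg2} follows from $|x\wedge y|\le|x||y^\perp|+|x^\perp||y|$. \qed

\section{Proof of Lemma \ref{tail}}\label{appB}
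We construct an approximate solution of WKB type, in the spirit of \cite{AKMM}, and compare it with the exact solution by means of Lemma \ref{stair}. Put $\delta=(\ve/|k|)^{12}$.

Let $X_n$ be the space of functions in $W^{n,2}(\C)$ that vanish outside $D_R$. We use Sobolev norms with $\|u\|_{X_{n-1}}\le\|u\|_{X_n}$ and $\|\partial u\|_{X_{n-1}}\le\|u\|_{X_n}$. For $n\ge2$, the space $W^{n,2}(\C)$ is an algebra on which $\Be$ is bounded. Set $\Lambda=4\|A\|_{X_{15}}$ and
\[
 N(u)=-\frac ik(\partial S)u+\frac1{k^2}\,u\,\Be(Au).
\]
Choose $k_0\ge4$ so large that, for $|k|\ge k_0$ and $2\le n\le15$, the map $N$ is $\frac12$-Lipschitz on the ball of radius $\Lambda$ in $X_n$.

Starting from $u_0=0$, define $u_j$ in this ball of $X_{16-j}$ by
\[
 u_j+N(u_j)=A-\frac\ve k\partial u_{j-1},\qquad j=1,\dots,12 .
\]
The right side has norm at most $\Lambda/2$, so the contraction principle applies. For $j\ge2$,
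\[
 \|u_j-u_{j-1}\|_{X_{16-j}}\le\frac{2\ve}{|k|}\|u_{j-1}-u_{j-2}\|_{X_{17-j}} .
\]
Hence $f=u_{12}/k$ satisfies
\[
 r:=\ve\partial f+\big(k-i\partial S+\Be(Af)\big)f-A=\frac\ve k\,\partial(u_{12}-u_{11}),
 \qquad\|r\|_\infty\le C\delta .
\]
Both $f$ and $r$ vanish outside $D_R$. Increasing $k_0$, we may assume that $|f|\le1/2$. Put
\[
 \psi_1'=\exp\big((kz+\Ca(Af))/\ve\big),\qquad\psi_2'=fe^{-iS/\ve}\psi_1'.
\]
With $q=Ae^{iS/\ve}$, we have
\[
 \ve\db\psi_1'=q\psi_2',\qquad \ve\partial\psi_2'=\bar q\psi_1'+re^{-iS/\ve}\psi_1'.
\]
Thus $F_\lambda'=\lambda\psi_1'+\bar\lambda\overline{\psi_2'}$ has no zeros, and $|\ve\db F_\lambda'-q\overline{F_\lambda'}|\le2|r||F_\lambda'|$.

Let $F_\lambda$ be formed from the exact solution as in \eqref{real}. Let $\Xi=\xi+i\vartheta$ be the branch of $\ve\log(F_\lambda/F_\lambda')$ that vanishes at infinity. Then
\[
 |\db\Xi|\le2A|\sin(\vartheta/\ve)|+2|r| .
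\]
In particular, $\Xi=\Ca\db\Xi$ is bounded by $C$ and is holomorphic for $|z|>R$. By Lemma \ref{similar}, $\Xi=\gamma_\lambda/z+O(|z|^{-2})$, where
\begin{equation}\label{gamma}
 \gamma_\lambda=\Ca|s^\ve|^2(k)-\frac1\pi\int Af\,d^2z+\ve\bar\lambda^2\,\overline{s^\ve(k)} .
\end{equation}
The gradients of $\xi$ and $\beta(\vartheta/\ve)$ lie in $L^2(\C)$, so their wedge product has integral zero. Applying Lemma \ref{stair} on $D_R$, we find
\[
 \int_{|z|>R}b(\vartheta/\ve)|\partial\Xi|^2\,d^2z=-\int_{D_R}b(\vartheta/\ve)J(\Xi)\,d^2z\le C\delta .
\]

We use Landau's theorem: a holomorphic function $\phi$ on the unit disc with $\phi(0)=0$ and $|\phi|\le C$ takes every value of modulus less than $|\phi'(0)|^2/(6C)$. Apply it to $\phi(\zeta)=\Xi(R/\zeta)$. It shows that the image of $\{|z|>R\}$ under $\Xi$ contains a square $(-l,l)^2$, except possibly its centre, with $l\ge|\gamma_\lambda|^2/C$. By the area formula and \eqref{beta}, the left side above is at least
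\[
 2l\int_{-l}^lb(y/\ve)\,dy=4l\ve\,\beta(l/\ve)\ge2l^2 .
\]
Hence $|\gamma_\lambda|\le C\delta^{1/4}$. Subtracting \eqref{gamma} for $\lambda=1$ and $\lambda=i$ gives $2\ve|s^\ve(k)|\le C(\ve/|k|)^3$. \qed

\begin{thebibliography}{99}
\bibitem{AKMM} O.~Assainova, C.~Klein, K.~D.~T.-R.~McLaughlin, P.~D.~Miller, \emph{A study of the direct spectral transform for the defocusing Davey--Stewartson II equation in the semiclassical limit}, Comm. Pure Appl. Math. 72 (2019).
\bibitem{ACFJ} K.~Astala, A.~Clop, D.~Faraco, J.~J\"a\"askel\"ainen, \emph{Manifolds of quasiconformal mappings and the nonlinear Beltrami equation}, J. Anal. Math. 139 (2019).
\bibitem{AIM} K.~Astala, T.~Iwaniec, G.~Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.
\bibitem{AP} K.~Astala, L.~P\"aiv\"arinta, \emph{Calder\'on's inverse conductivity problem in the plane}, Ann. of Math. 163 (2006).
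\bibitem{BCLS} J.-M.~Barbaroux, H.~D.~Cornean, L.~Le~Treust, E.~Stockmeyer, \emph{Resolvent convergence to Dirac operators on planar domains}, arXiv:1810.02957.
\bibitem{BC} R.~Beals, R.~R.~Coifman, \emph{Linear spectral problems, non-linear equations and the $\db$-method}, Inverse Problems 5 (1989).
\bibitem{BKMP} B.~Benhellal, N.~K\"orner, D.~Machado, K.~Pankrashkin, \emph{MIT bag model and infinite mass limit in non-smooth domains}, arXiv:2609.08791.
\bibitem{Br} F.~E.~Browder, \emph{Convergence of approximants to fixed points of nonexpansive nonlinear mappings in Banach spaces}, Arch. Rational Mech. Anal. 24 (1967).
\bibitem{CG} R.~Carles, C.~Gallo, \emph{WKB analysis of non-elliptic nonlinear Schr\"odinger equations}, Commun. Contemp. Math. 22 (2020).
\bibitem{JLM} S.~Jin, C.~D.~Levermore, D.~W.~McLaughlin, \emph{The semiclassical limit of the defocusing NLS hierarchy}, Comm. Pure Appl. Math. 52 (1999).
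\bibitem{KR} C.~Klein, K.~Roidot, \emph{Numerical study of the semiclassical limit of the Davey--Stewartson II equations}, Nonlinearity 27 (2014).
\bibitem{KSS} C.~Klein, J.~Sj\"ostrand, N.~Stoilov, \emph{Large $|k|$ behavior of complex geometric optics solutions to d-bar problems}, Comm. Pure Appl. Math. 76 (2023).
\bibitem{KMR} B.~Konopelchenko, L.~Mart\'inez Alonso, O.~Ragnisco, \emph{The $\db$-approach to the dispersionless KP hierarchy}, J. Phys. A 34 (2001).
\bibitem{LL} P.~D.~Lax, C.~D.~Levermore, \emph{The small dispersion limit of the Korteweg--de Vries equation I--III}, Comm. Pure Appl. Math. 36 (1983).
\bibitem{MT} R.~Magnanini, G.~Talenti, \emph{On complex-valued solutions to a 2D eikonal equation. Part one: qualitative properties}, Contemp. Math. 238 (1999).
\bibitem{Mi} G.~J.~Minty, \emph{Monotone (nonlinear) operators in Hilbert space}, Duke Math. J. 29 (1962).
\bibitem{NRT} A.~Nachman, I.~Regev, D.~Tataru, \emph{A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey--Stewartson equation and to the inverse boundary value problem of Calder\'on}, Invent. Math. 220 (2020).
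\bibitem{Pe} P.~A.~Perry, \emph{Global well-posedness and long-time asymptotics for the defocussing Davey--Stewartson II equation in $H^{1,1}(\C)$}, J. Spectr. Theory 6 (2016).
\bibitem{SV} E.~Stockmeyer, S.~Vugalter, \emph{Infinite mass boundary conditions for Dirac operators}, J. Spectr. Theory 9 (2019).
\bibitem{Su} L.-Y.~Sung, \emph{An inverse scattering transform for the Davey--Stewartson II equations I--III}, J. Math. Anal. Appl. 183 (1994).
\end{thebibliography}
\end{document}
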